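\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\kbar{\overline k}
\def\GL{\mathrm{GL}}
\def\Id{\mathrm{Id}}
\def\ord{\operatorname{ord}}
\def\mg{\mathfrak m}
\def\ngot{\mathfrak n}
\def\pg{\mathfrak p}

\begin{document}
\title{Computing the Galois Group and the Algebraic Relations of a Linear Mahler System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear Mahler system has the form $\sigma(Y)=AY$, where $A$ is an invertible matrix over $\overline{\Q}(z_1,\ldots,z_m)$ and $\sigma$ is a monomial substitution such as $z\mapsto z^q$.
We give an algorithm that computes the Galois group of such a system, for any order and any number of variables, provided the matrix of the substitution has no eigenvalue of modulus one. From it we compute all algebraic relations among the coordinates of a power series solution. We deduce an algorithm for the ideal of algebraic relations among arbitrary values of one-variable Mahler functions at algebraic points. In particular, algebraic independence of automatic real numbers is decidable.
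\end{abstract}

\section{Introduction}

The generating series of automatic sequences satisfy Mahler systems $Y(z^q)=A(z)Y(z)$. The theorems of Nishioka \cite{Ni}, Philippon \cite{Ph} and Adamczewski--Faverjon \cite{AF17,AF20} reduce the algebraic relations among values of such series to relations among functions. Several variables are needed when the values are taken at different points. Relations among functions are governed by a difference Galois group, and the direct problem is to compute this group.

The direct problem was solved for differential systems by Hrushovski \cite{Hr} (after Compoint--Singer \cite{CS} in the reductive case), and for the shift $z\mapsto z+1$ by Feng \cite{Fe18}. For Mahler equations in one variable, order two was treated by Roques \cite{Ro} and order three by Dreyfus--Poulet \cite{DP}. In any order, one can compute rational solutions and first-order factors \cite{CDDM18,CDDM25} and \emph{linear} relations \cite{AF18}. We know of no earlier algorithm for the group, or for the algebraic relations, in arbitrary order, even in one variable. The shift case benefits from the facts that $\overline{\Q}(z)$ has no proper finite difference field extension and that the Galois torsor has a rational point. Both fail for Mahler systems. In several variables, one also needs a bound on the degrees of rational solutions.

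We start from the idea of Aparicio-Monforte, Compoint and Weil \cite{ACW}: a system is reduced by making its semi-invariants constant, and a matrix that does so is found by solving polynomial equations over the algebraic closure of the base field. They obtain the constants by evaluation at an ordinary point, which has no general substitute here. Instead, we bound the degrees of all semi-invariants in a given construction (proposition~\ref{bound}). This lets us choose the polynomial equations by quantifier elimination, and any one of their solutions then reveals the constants (proposition~\ref{constant}).

Our main result (theorem~\ref{main}) is that the Galois group and the Picard--Vessiot ring of a Mahler system are computable, in any order and any number of variables. We then compute the ideal of relations among the coordinates of a power series solution (theorem~\ref{functions}). Finally, we compute the ideal of relations among finitely many values of Mahler functions, with no restriction on the exponents $q$ or on how the points are related (theorem~\ref{values}). For $E$-functions, the counterpart of this last result is due to Fischler and Rivoal \cite{FR}.

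The division of the computation into an approximation of the group and a toric step is that of Hrushovski and Feng, and we use their group-theoretic degree bound. We make no claim of efficiency. Our hypothesis on the substitution covers every case with constant field $\overline{\Q}$ in at most three variables. In four or more variables, eigenvalues of modulus one that are not roots of unity remain untreated.

Section~\ref{s2} sets up the Galois theory and the reduction principle. Section~\ref{s3} contains the degree bound and the other facts specific to monomial substitutions. Section~\ref{s4} gives the procedure and proves it correct. Section~\ref{s5} treats algebraic relations, and section~\ref{s6} works out two examples.

\section{Reduced Forms of Linear Mahler Systems}\label{s2}

\subsection{Difference Galois Group}\label{galois}

Let $C=\overline{\Q}\subset\mathbb C$ and $k=C(z_1,\ldots,z_m)$. Throughout, $T$ is an $m\times m$ integer matrix with $\det T\ne0$ and \emph{with no eigenvalue of modulus one}. We define an endomorphism $\sigma$ of $k$ over $C$ by
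$$\sigma(z^\lambda)=z^{T\lambda},\qquad\lambda\in\Z^m.$$
The classical case is $m=1$, $T=q\ge2$. If $T$ had a root of unity as an eigenvalue, $\sigma$ would fix a nonconstant function. For $m\le3$ our hypothesis excludes nothing else, since an algebraic integer of modulus one and degree at most three is a root of unity. Under the hypothesis, the fixed field of $\sigma$ is $C$ (corollary~\ref{subspaces}).

The same formula defines $\sigma$ on $k_\ell=C(z_1^{1/\ell},\ldots,z_m^{1/\ell})$. Everything we prove for $(k,\sigma)$ applies to $(k_\ell,\sigma^p)$. We fix an extension of $\sigma$ to $\kbar$ compatible with these formulas.

A \emph{difference module} is a finite-dimensional $k$-space with a $\sigma$-semilinear map, also written $\sigma$, that sends bases to bases. This map preserves linear independence. Hence stable subspaces and the quotients by them are difference modules.

Consider a system $[A]:\sigma(Y)=AY$ with $A\in\GL_n(k)$. Let $X$ be an $n\times n$ matrix of indeterminates and put
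$$R=k[X,1/\det X],\qquad\sigma(X)=AX.$$
Let $R_d$ be the space of polynomials in $X$ of degree at most $d$. The ring $R$ is a directed union of the difference modules $(\det X)^{-j}R_d$. A \emph{$\sigma$-ideal} is an ideal $I$ with $\sigma(I)\subset I$. Since $R/I$ is a union of difference modules,
\begin{equation}\label{reflexive}
\sigma(F)\in I\ \Longrightarrow\ F\in I .
\end{equation}
The group $\GL_n(C)$ acts on $R$ by right translations, which commute with $\sigma$. For $W\subset R$, let $V(W)$ be its set of zeros in $\GL_n(\kbar)$.

Let $\mg$ be a maximal $\sigma$-ideal, that is, one maximal among proper $\sigma$-ideals. The quotient $R/\mg$ is the \emph{Picard--Vessiot ring}. The stabilizer $G\subset\GL_n(C)$ of $\mg$ is the \emph{Galois group}. We use the following results of \cite[Chapter 1]{PS}.
\begin{enumerate}
\item[(PV1)] The ideal $\mg$ is radical, and $V(\mg)=P\,G(\kbar)$ for any $P\in V(\mg)$.
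\item[(PV2)] The zero sets of the maximal $\sigma$-ideals are the sets $V(\mg)c$ with $c\in\GL_n(C)$.
\item[(PV3)] A difference ring with no nontrivial $\sigma$-ideal, finitely generated over a difference field with constants $C$, has constants $C$.
\end{enumerate}
In \cite{PS}, $\sigma$ is assumed bijective, and we use (PV3) only in that case. Statements (PV1) and (PV2) thus hold over $k^\infty=\bigcup_j\sigma^{-j}(k)$. They descend to $k$. Indeed, if $M$ is a difference module, a high power of $\sigma$ sends a basis of a stable subspace of $k^\infty\otimes M$ to a basis lying in $M$. So extension of scalars identifies the $\sigma$-ideals of $R$ with those of $k^\infty\otimes R$.

We freely use the standard algorithms for polynomial ideals over $C$, $k$ and $\kbar$: membership, elimination, radicals, irreducible components, degrees and finding a point. We also use the decidability of the first-order theory of $C$. A true existential statement has a witness that can be found by enumeration.

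\subsection{Reduction by Making Semi-Invariants Constant}

The change of variables $Y=PZ$ replaces $A$ by $P[A]=\sigma(P)^{-1}AP$.

\begin{definition}
A matrix $P\in\GL_n(\kbar)$ is a \emph{reduction matrix} if $P[A]\in G(\kbar)$. A \emph{semi-invariant} of a difference module is a nonzero vector spanning a stable line.
\end{definition}

A stable subspace of dimension $s$ in $M$ is determined by its Pl\"ucker vector, which is a semi-invariant of $\Lambda^sM$. The next proposition adapts the reduction procedure of \cite{ACW}. The equations $W=0$ take the place of their system $(S)$.

\begin{proposition}\label{constant}
Let $W=\mg\cap R_d$. Let $W_0$ be the space of polynomials in $C[X]$ of degree at most $d$ that vanish on $G$, and let $H\subset\GL_n(C)$ be its zero set. Then $H$ is an algebraic group containing $G$, and every $P\in V(W)$ satisfies
$$\{F(PX):F\in\kbar\otimes_kW\}=\kbar\otimes_CW_0,\qquad V(W)=P\,H(\kbar),\qquad P[A]\in H(\kbar).$$
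\end{proposition}

\begin{proof}
Let $h\in H$ and $F\in W_0$. For $g\in G$ we have $F(gX)\in W_0$, so $F(gh)=0$. Thus $F(Xh)\in W_0$. Conversely, if right translation by $h$ preserves $W_0$, evaluation at $X=\Id$ gives $h\in H$. So $H$ is the stabilizer of $W_0$ and is a group. Moreover, $\kbar\otimes W_0$ consists of all polynomials of degree at most $d$ vanishing on $H(\kbar)$. It is therefore stable under left translation by $H(\kbar)$.

For $P_0\in V(\mg)$, the first equality follows from (PV1), and the second follows from the first. Any $P\in V(W)$ is then $P_0h$ with $h\in H(\kbar)$, so both equalities hold for $P$.

Finally, $(\sigma F)(A^{-1}\sigma(P))=\sigma(F(P))=0$ for $F\in W$. As $\sigma(W)$ spans $W$, we get $A^{-1}\sigma(P)\in P\,H(\kbar)$. This is the last assertion.
\end{proof}

In particular, $H$ can be computed from $W$: substitute $PX$ for $X$ and take the reduced echelon basis, which has constant coefficients. For large $d$ we have $H=G$, so every point of $V(\mg)$ is a reduction matrix.

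No value of $d$ depending only on $n$ ensures that $H=G$, but one comes close. For an algebraic group $H$, let $H^u$ be the subgroup generated by its unipotent elements. It is closed, connected and normal, and it is the common kernel of the characters of $H^\circ$.

\begin{proposition}[Hrushovski \cite{Hr}, Feng \cite{Fe15,Fe18}]\label{proto}
There is a computable integer $d(n)$ such that every algebraic subgroup $G\subset\GL_n(C)$ lies in an algebraic subgroup $H_1$ that is defined by polynomials of degree at most $d(n)$ and satisfies $H_1^u\subset G$.
\end{proposition}

See \cite{AMP} for improved bounds. For $d=d(n)$, the group $H$ of proposition~\ref{constant} lies in $H_1$, and so
\begin{equation}\label{sandwich}
H^u\subset G\subset H .
\end{equation}

\section{Semi-Invariants of Mahler Systems}\label{s3}

\subsection{A Degree Bound}

Let $\Phi$ be the endomorphism of the torus $\mathbb G_{\mathrm m}^m$ that induces $\sigma$. It is finite, surjective and \'etale. Write $S={}^tT$. By hypothesis, $\mathbb R^m$ is the direct sum of two $S$-stable subspaces, on which the eigenvalues have modulus less than one and greater than one respectively. We write $\xi=\xi^-+\xi^+$ accordingly.

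Let $F$ be a nonzero scalar, vector or matrix with entries in $C[z^{\pm1}]$. Its \emph{width} is
$$w_F(\xi)=\max_\lambda\langle\xi,\lambda\rangle-\min_\lambda\langle\xi,\lambda\rangle\qquad(\xi\in\mathbb R^m),$$
where $\lambda$ runs over the exponents occurring in the entries of $F$. This is a seminorm. For nonzero products, with $g$ a scalar, we have
$$w_{gF}=w_g+w_F,\qquad w_{FF'}\le w_F+w_{F'},\qquad w_{\sigma F}(\xi)=w_F(S\xi).$$
The following argument sums in both directions of the dynamics, as in Silverman's construction of canonical heights \cite{Si}.

\begin{lemma}\label{seminorm}
One can compute a number $\kappa(T)$ with the following property. If a seminorm $w$ satisfies $|w(S\xi)-w(\xi)|\le c\|\xi\|$ for all $\xi$, then $w(\xi)\le c\,\kappa(T)\|\xi\|$ for all $\xi$.
\end{lemma}

\begin{proof}
The vectors $S^j\xi^-$ and $S^{-j}\xi^+$ tend to $0$, and $w$ is continuous. Telescoping gives
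$$w(\xi)\le w(\xi^-)+w(\xi^+)\le c\sum_{j\ge0}\|S^j\xi^-\|+c\sum_{j\ge1}\|S^{-j}\xi^+\|.$$
The two projections have algebraic entries. We can find $j$ such that $S^j$ and $S^{-j}$ have norm at most $1/2$ on the respective subspaces. This bounds both sums effectively.
\end{proof}

\begin{proposition}\label{bound}
Given $A\in\GL_N(k)$, one can compute an integer $\delta$ with the following property. Every nonzero $y\in k^N$ such that $\sigma(y)$ is proportional to $Ay$ is itself proportional to a vector of polynomials of degree at most $\delta$ in each variable.
\end{proposition}

\begin{proof}
Multiplying by scalars, we may assume that $A$ and $y$ have entries in the factorial ring $C[z^{\pm1}]$ and that the entries of $y$ are coprime. Their common zero set in the torus has codimension at least two, and so does its preimage under $\Phi$. Hence the entries of $\sigma(y)$ are coprime too.

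Let $A'$ be the adjugate of $A$. By coprimality,
$$Ay=g\,\sigma(y),\qquad A'\sigma(y)=g'y$$
with nonzero Laurent polynomials $g,g'$. Taking widths, we get
$$w_y(S\xi)\le w_y(\xi)+w_A(\xi),\qquad w_y(\xi)\le w_y(S\xi)+w_{A'}(\xi).$$
Choose $c$ such that $w_A$ and $w_{A'}$ are at most $c\|\cdot\|$. By lemma~\ref{seminorm}, the width of $y$ in each coordinate direction is at most $c\,\kappa(T)$. It remains to multiply $y$ by a monomial.
\end{proof}

\begin{corollary}\label{subspaces}
\begin{enumerate}
\item The fixed field of $\sigma$ in $k$ is $C$.
\item Given a difference module $M$ with a basis, one can compute $\delta$ such that every stable subspace is spanned by vectors with polynomial coordinates of degree at most $\delta$ in each variable.
\item One can compute a $C$-basis of the solutions in $k^N$ of a Mahler system.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) If $\sigma(g)=g$, apply the preceding proof to $y=(g,1)$ and $A=\Id$, with $c=0$.

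(2) Apply proposition~\ref{bound} to the exterior powers of $M$. By Cramer's rule, a subspace has a basis whose nonzero coordinates are Pl\"ucker coordinates, up to sign.

(3) If $y$ solves $[A]$, the proposition applies to $(y,1)$ and $A\oplus1$. This bounds the degrees of a common denominator and of the numerators of $y$. For each $s$, the existence of $s$ solutions linearly independent over $C$ is then a first-order statement over $C$. By (1) the solution space has dimension at most $N$. We find the largest such $s$ and a witness.
\end{proof}

\begin{corollary}\label{findW}
Given $[A]$ and $d$, one can compute a subspace $W\subset R_d$ that equals $\mg\cap R_d$ for some maximal $\sigma$-ideal $\mg$.
\end{corollary}

\begin{proof}
Let $W$ have maximal dimension among the stable subspaces of $R_d$ that generate a proper ideal of $R$. This ideal lies in a maximal $\sigma$-ideal $\mg$, and maximality gives $W=\mg\cap R_d$.

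To find such a $W$, take $F_1,\ldots,F_s\in C[z,X]$ with undetermined coefficients, of degree at most $d$ in $X$ and at most $\delta$ in each $z_j$, where $\delta$ is given by corollary~\ref{subspaces}(2). Linear independence of the $F_i$ over $k$ and stability of their span are expressed by minors. They are first-order conditions on the coefficients.

The $F_i$ generate a proper ideal of $R$ exactly when the constructible set
$$\{z\in C^m:\ \exists X\in\GL_n(C),\ F_1(z,X)=\cdots=F_s(z,X)=0\}$$
is Zariski dense. This is also a first-order condition, since a constructible subset of $C^m$ is dense if and only if some $m+1$ of its translates cover $C^m$. We find the largest $s\le\dim R_d$ for which the conditions can be met, and a witness.
\end{proof}

\subsection{Finite Difference Algebras}

For $m=1$, the following description is known; see \cite{Ro}.

\begin{lemma}\label{kummer}
Let $E$ be a finite reduced $k$-algebra with a ring endomorphism $\sigma$ that makes it a difference module. Then each field factor of $E$ is generated over $k$ by roots of monomials. For $\ell=(\dim E)!$, the algebra $k_\ell\otimes E$ is a product of copies of $k_\ell$.
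\end{lemma}

\begin{proof}
The map $k\otimes_{\sigma,k}E\to E$, $a\otimes e\mapsto a\sigma(e)$, is an isomorphism of $k$-algebras. Let $\mathcal Y$ be the normalization of the torus in $E$. Normalization commutes with \'etale base change, so $\Phi^*\mathcal Y\simeq\mathcal Y$. The branch locus $D$ therefore satisfies $\Phi^{-1}(D)=D$.

By purity of the branch locus, $D$ is defined by one squarefree Laurent polynomial $b$. Since $\Phi$ is \'etale, $\sigma(b)$ is squarefree, so it is $b$ times a unit. Hence $w_b\circ S=w_b$. Lemma~\ref{seminorm} gives $w_b=0$, so $b$ is a unit and $\mathcal Y$ is an \'etale cover.

A connected \'etale cover of the torus is an isogeny. Its function field is generated by the $z^\lambda$, with $\lambda$ in a lattice containing $\Z^m$ whose index is the degree of the cover. Here the degree divides $\ell$, which gives both assertions.
\end{proof}

\subsection{Multiplicative Relations Between First-Order Equations}

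We linearize by logarithmic derivatives, a device used by Hardouin \cite{Ha} for hypertranscendence.

\begin{lemma}\label{lattice}
Given $a_1,\ldots,a_r\in k^\times$, write $a^e=\prod_i a_i^{e_i}$. One can compute a basis of
$$L=\{e\in\Z^r:\ a^e=\sigma(g)/g\text{ for some }g\in k^\times\},$$
together with an element $g$ for each basis vector.
\end{lemma}

\begin{proof}
Put $\nabla g=(z_j\,\partial_{z_j}g/g)_j\in k^m$. The chain rule gives $\nabla(\sigma g)=T\sigma(\nabla g)$. If $a^e=\sigma(g)/g$, then $(\eta,e)=(\nabla g,e)$ is a rational solution of the Mahler system
$$\sigma(\eta)=T^{-1}\Big(\eta+\sum_ie_i\nabla a_i\Big),\qquad\sigma(e)=e .$$
Compute a basis of its rational solutions and a common denominator $b$ of that basis.

Let $\pi$ be an irreducible factor of the numerator or denominator of $g$, other than a variable. Choose $j$ with $\partial_{z_j}\pi\neq0$. Then the $j$-th coordinate of $\nabla g$ has a pole along $\pi$, so $\pi$ divides $b$. Thus, up to a constant, $g=\prod_\pi\pi^{\nu_\pi}$, where $\pi$ runs over the variables and the irreducible factors of $b$. This finite set does not depend on $e$.

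Factor the $a_i$ and the $\sigma(\pi)$. The equality $a^eg=\sigma(g)$ becomes a system of homogeneous linear equations in the integers $(e,\nu)$, together with one condition $\prod_i c_i^{e_i}\prod_\pi c_\pi^{\nu_\pi}=1$ on known algebraic numbers. The lattice of multiplicative relations among algebraic numbers is computable \cite{Ma}. We thus obtain the lattice of all solutions $(e,\nu)$, and $L$ is its projection.
\end{proof}

\section{A Procedure for Computing the Galois Group}\label{s4}

\subsection{The Procedure}

\noindent{\bf Input:} a Mahler system $[A]$ of order $n$.
\begin{enumerate}
\item For $d=d(n)$, compute $W$ by corollary~\ref{findW}. Find a point of $V(W)$ and obtain the group $H$ by proposition~\ref{constant}.
\item Put $\ell=[H:H^\circ]!$ and $B=k_\ell\otimes(R/\sqrt{WR})$. Choose a primitive idempotent $\varepsilon$ of $B$. Let $p\ge1$ be minimal with $\sigma^p(\varepsilon)=\varepsilon$. Put $\tau=\sigma^p$ and $B_1=\varepsilon B$.
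\item Find a basis $\chi_1,\ldots,\chi_r$ of the characters of $H^\circ$. Find nonzero $u_i\in B_1$ with $u_i(Xh)=\chi_i(h)u_i(X)$ for $h\in H^\circ$. Compute $a_i\in k_\ell^\times$ with $\tau(u_i)=a_iu_i$.
\item Apply lemma~\ref{lattice} over $(k_\ell,\tau)$. This gives a basis $e^{(1)},\ldots,e^{(s)}$ of $L$ and elements $g_1,\ldots,g_s$. Let $\ngot$ be the ideal of $B_1$ generated by the $u^{e^{(j)}}-g_j\varepsilon$.
\item Let $J$ be the ideal of $B$ generated by $\varepsilon_0=1-\sum_{i=0}^{p-1}\sigma^i(\varepsilon)$ and by $\ngot,\sigma(\ngot),\ldots,\sigma^{p-1}(\ngot)$. Return its preimage $I$ in $R$, a point $P\in V(I)$, and equations for $P^{-1}V(I)$.
\end{enumerate}

\subsection{Correctness}

We first check that \eqref{sandwich} survives the extension of scalars in Step 2.

\begin{lemma}\label{stable}
The preimage in $R$ of a maximal $\sigma$-ideal of $B$ is a maximal $\sigma$-ideal. Every maximal $\sigma$-ideal of $B$ is stable under $H^u$.
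\end{lemma}

\begin{proof}
View the ideal as a maximal $\sigma$-ideal $\mg'$ of $k_\ell\otimes R$ containing $W$. The ring $(k_\ell\otimes R)/\mg'$ is integral over $R/(\mg'\cap R)$. By lying over, a proper $\sigma$-ideal of the smaller ring generates a proper $\sigma$-ideal of the larger one, and so it is zero. This proves the first assertion.

Write $W=\mg\cap R_d$, and let $G$ be the stabilizer of $\mg$. By (PV2), $V(\mg'\cap R)=V(\mg)c$ for a constant matrix $c$. This set lies in $V(W)$, so $c\in H$ by proposition~\ref{constant}. It contains $V(\mg')$ and, by integrality, has the same dimension. By (PV1) over $k_\ell$, the stabilizer of $\mg'$ is then a subgroup of $c^{-1}Gc$ of the same dimension. It therefore contains $c^{-1}G^\circ c$. This group contains $H^u$ by \eqref{sandwich}, because $H^u$ is connected and normal in $H$.
\end{proof}

\begin{theorem}\label{main}
Let $T$ be a nonsingular integer matrix with no eigenvalue of modulus one, and let $A\in\GL_n(k)$. Every step of the procedure is effective. Its output consists of a maximal $\sigma$-ideal of $R$, a reduction matrix, and equations for the Galois group of $[A]$.
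\end{theorem}

\begin{proof}
\emph{Steps 1 and 2.} Step 1 was justified above. By proposition~\ref{constant}, $R/\sqrt{WR}$ becomes isomorphic to $\kbar[H]$ over $\kbar$, compatibly with right translations. Its algebra $E$ of $H^\circ$-invariants is therefore reduced of dimension $[H:H^\circ]$. It is stable under $\sigma$, so it is a difference module.

By lemma~\ref{kummer}, $k_\ell\otimes E$ is split. Hence the primitive idempotents of $B$ correspond to the irreducible components of $V(W)$. The injective ring endomorphism $\sigma$ sends them to as many nonzero orthogonal idempotents, so it permutes them. Thus $p$ exists. Choosing a point on the component of $\varepsilon$ gives an $H^\circ$-equivariant isomorphism
\begin{equation}\label{triv}
\kbar\otimes_{k_\ell}B_1\simeq\kbar[H^\circ].
\end{equation}

\emph{Step 3.} Let $\mathfrak h$ be the Lie algebra of $H$. The Lie algebra of $H^u$ is $[\mathfrak h,\mathfrak h]+\mathfrak u$, where $\mathfrak u$ is the Lie algebra of the unipotent radical. The latter is the intersection of $\mathfrak h$ with the radical of the associative matrix algebra generated by $\mathfrak h$ and $\Id$. So $r=\dim H^\circ/H^u$ is computable. Enumerate the $r$-tuples of regular functions on $H^\circ$ until one consists of characters whose common kernel is connected of codimension $r$. That kernel is $H^u$, so the tuple is a basis of the character group.

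By \eqref{triv}, the elements of $B_1$ of weight $\chi_i$ form a line over $k_\ell$, and its nonzero elements are units. We find $u_i$ by enumeration. As $\tau$ commutes with right translations, it preserves this line. This gives $a_i$.

The isomorphism \eqref{triv} also shows that the $H^u$-invariants of $B_1$ form a Laurent polynomial ring $D=k_\ell[u_1^{\pm1},\ldots,u_r^{\pm1}]$. Over $\kbar$, the inclusion $D\subset B_1$ corresponds to the $H^u$-torsor $H^\circ\to H^\circ/H^u$. Hence $B_1$ is faithfully flat over $D$. By descent, every $H^u$-stable ideal of $B_1$ is generated by its intersection with $D$.

\emph{Step 4: $\ngot$ is a maximal $\tau$-ideal.} Let $\ngot_0$ be the ideal of $D$ generated by the same binomials. It is a $\tau$-ideal, since $\tau$ multiplies the $j$-th binomial by $a^{e^{(j)}}$. The quotient $D/\ngot_0$ has a basis of monomials $u^e$, with $e$ running over representatives of $\Z^r/L$.

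In a nonzero $\tau$-ideal of this quotient, choose a nonzero element with as few terms as possible. After multiplication by a unit, it is $F=1+\sum_{e\notin L}c_eu^e$. Then $\tau(F)-F$ has fewer terms, so it vanishes and $\tau(c_e)a^e=c_e$. If $c_e\ne0$, this says that $e\in L$. Hence $F=1$, and $\ngot_0$ is a maximal $\tau$-ideal of $D$. By faithful flatness, $\ngot=\ngot_0B_1$ is proper.

The map $J'\mapsto\varepsilon J'$ is an order isomorphism from the $\sigma$-ideals of $B$ containing $\varepsilon_0$ to the $\tau$-ideals of $B_1$. It is surjective by the construction of Step 5. Moreover, \eqref{reflexive} shows that $F\in J'$ if and only if $\varepsilon\sigma^{p-i}(F)\in\varepsilon J'$ for $0\le i<p$, which recovers $J'$ from $\varepsilon J'$.

Now let $\ngot'$ be a maximal $\tau$-ideal of $B_1$ containing $\ngot$. It corresponds to a maximal $\sigma$-ideal of $B$. By lemma~\ref{stable}, and because $H^u$ fixes $\varepsilon$, the ideal $\ngot'$ is $H^u$-stable. So it is generated by $\ngot'\cap D$. This is a proper $\tau$-ideal containing $\ngot_0$, hence equal to $\ngot_0$. We conclude that $\ngot'=\ngot$.

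\emph{Step 5.} By the same correspondence, $J$ is a maximal $\sigma$-ideal of $B$. By lemma~\ref{stable}, $I$ is a maximal $\sigma$-ideal of $R$. The remaining assertions follow from (PV1) and proposition~\ref{constant}, applied to $I$.
\end{proof}

\section{Algebraic Relations}\label{s5}

\subsection{Relations Between Mahler Functions}

Assume in this section that $T$ also has nonnegative entries. Then $\sigma$ acts injectively on $C[[z]]$ and on its fraction field $\mathcal K$. Let $f\in C[[z]]^n$ be a solution of $[A]$. It is given by $A$ and by a procedure returning its Taylor coefficients. Let $\sigma$ act on $k[Y]=k[Y_1,\ldots,Y_n]$ by $\sigma(Y)=AY$. The \emph{ideal of relations}
$$\pg=\{F\in k[Y]:F(f)=0\}$$
is a prime $\sigma$-ideal.

Part 1 of the next lemma is classical \cite[Chapter 3]{Ni}, and the other parts are familiar in one variable. See also \cite{Br} for recent work on Mahler functions of several variables.

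\begin{lemma}\label{series}
\begin{enumerate}
\item The fixed field of $\sigma$ in $\mathcal K$ is $C$.
\item The field $k$ is algebraically closed in $k(f)$.
\item One can decide whether a given $F\in k[Y]$ lies in $\pg$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give the variables positive weights that are linearly independent over $\Q$. A nonzero series has a unique term of least weight. Taking quotients defines a leading term $cz^{\nu(g)}$ for every $g\in\mathcal K^\times$.

For a series $F$, we have $\nu(\sigma^jF)=T^j\lambda$, where $\lambda$ is one of the finitely many exponents of $F$ that are minimal for the product order. So if $\sigma(g)=g$, the vectors $T^{-j}\nu(g)$ lie in a finite set. As no eigenvalue of $T$ is a root of unity, $\nu(g)=0$. If $g-c$ were nonzero, it would be fixed by $\sigma$ and have a nonzero leading exponent. Hence $g=c$.

(2) The ring $k[f]$ is a union of difference modules. Clearing denominators shows that $\sigma$ preserves $k$-linear independence in $k(f)$. The algebraic closure of $k$ in $k(f)$ is finite over $k$ and stable, so it is a difference module. By lemma~\ref{kummer}, it is generated by roots of monomials. Since $C[[z]]$ is factorial, a root of a monomial that lies in $\mathcal K$ already lies in $k$.

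(3) We may assume $F\ne0$. Compute a basis $F_1,\ldots,F_s\in C[z,Y]$ of the $k$-span of the $\sigma^i(F)$, and put $g=(F_1(f),\ldots,F_s(f))$. Then $F(f)=0$ if and only if $g=0$.

For each variable $z_i$, the monomials $\sigma^j(z_i)$ are pairwise distinct. We can therefore find $j$ such that $\sigma^j(z_1),\ldots,\sigma^j(z_m)$ all have degree at least two. The $\sigma^j(F_i)$ form another basis of the same space. This gives an identity $bg=Q\sigma^j(g)$, with $b\in C[z]$ nonzero and $Q$ a polynomial matrix. Let $\ord$ denote the order of vanishing at the origin. If $g\ne0$, then $\ord b+\ord g\ge2\ord g$. So it suffices to inspect the coefficients of $g$ up to degree $\ord b$.
\end{proof}

\begin{theorem}\label{functions}
Let $T$ be as in theorem~\ref{main}, with nonnegative entries. There is an algorithm that computes generators of the ideal of relations of any power series solution $f$ of $[A]$.
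\end{theorem}

\begin{proof}
Compute $\mg$ and $G$ by theorem~\ref{main}. Let $\Delta$ be the degree of the closure of $G$ in the space of matrices.

Let $K$ be the inversive closure of $k(f)$. Its constants are $C$ by lemma~\ref{series}(1). Divide $K\otimes_k(R/\mg)$ by a maximal $\sigma$-ideal. Both $K$ and $R/\mg$ embed in the quotient, whose constants are $C$ by (PV3). In this quotient $X^{-1}f$ is fixed by $\sigma$, so $f=Xc$ for some $c\in C^n$.

Hence the zero set of $\pg$ in $\kbar^n$ is the closure of $V(\mg)c$. By (PV1), it is the closure of a linear image of $G(\kbar)$. Linear images do not increase the degree, and a closed set of degree at most $\Delta$ is cut out by polynomials of degree at most $\Delta$ \cite{He}. So $\pg$ is the radical of the ideal generated by its subspace $\pg_\Delta$ of elements of degree at most $\Delta$.

This subspace is stable. Corollary~\ref{subspaces}(2) provides a finite-dimensional $C$-space $\mathcal V\subset C[z,Y]$ such that $\mathcal V\cap\pg$ spans $\pg_\Delta$ over $k$. For $j=1,2,\ldots$, compute
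$$\mathcal V_j=\{F\in\mathcal V:\ord F(f)\ge j\}.$$
These spaces decrease and have intersection $\mathcal V\cap\pg$, so they are eventually equal to it. We recognize when this happens by applying lemma~\ref{series}(3) to a basis of $\mathcal V_j$.
\end{proof}

\subsection{Relations Between Values}

For an integer $q\ge2$, a \emph{$q$-Mahler function} is a series $f\in C[[x]]$ satisfying
$$b_0(x)f(x)+b_1(x)f(x^q)+\cdots+b_n(x)f(x^{q^n})=0,\qquad b_i\in C[x],\quad b_0b_n\ne0 .$$
It is specified by this equation and sufficiently many initial coefficients. It converges near $0$ and is meromorphic in the unit disc \cite{Ra}.

A point $\beta$ is \emph{regular} for $[A]$ if $A$ is defined and invertible at $\Phi^j(\beta)$ for all $j\ge0$. We need the following special case of the lifting and purity theorems of \cite{AF20}; see also \cite[Section 2]{AF26}.

\begin{proposition}[Adamczewski, Faverjon]\label{AF}
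Let $q_1,\ldots,q_t\ge2$ be pairwise multiplicatively independent integers. For each $i$, let $\mathbf f_i$ be a vector of convergent power series over $C$ in $m_i$ variables, solving a Mahler system with $T=q_i\Id$. Let $\beta_i\in C^{m_i}$ be a regular point whose coordinates are multiplicatively independent and have modulus in $(0,1)$.
\begin{enumerate}
\item Suppose that $C(z)$ is algebraically closed in $C(z)(\mathbf f_i)$. Then every homogeneous relation over $C$ among the coordinates of $\mathbf f_i(\beta_i)$ is the specialization at $\beta_i$ of a relation over $C[z]$ among the coordinates of $\mathbf f_i$.
\item The ideal of relations over $C$ among the coordinates of $\mathbf f_1(\beta_1),\ldots,\mathbf f_t(\beta_t)$ is generated by the relations involving only one of these vectors.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{values}
For $1\le i\le s$, let $f_i$ be a $q_i$-Mahler function, and let $\alpha_i$ be an algebraic number with $0<|\alpha_i|<1$ that is not a pole of $f_i$. There is an algorithm that computes, from these data, generators of the ideal
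$$\{F\in C[Y_1,\ldots,Y_s]:F(f_1(\alpha_1),\ldots,f_s(\alpha_s))=0\}.$$
\end{theorem}

\begin{proof}
By elimination, we may replace the given numbers by any finite family of which they are known $C$-linear combinations.

\emph{Reduction to regular points.} Drop the index $i$. The function $f$ is a coordinate of a solution $F$ of a companion system $[A]$. Choose $\rho\in(0,1)$ such that $A$ and $A^{-1}$ have no pole in $0<|x|<\rho$. The identity $F(x)=A(x)^{-1}F(x^q)$ shows that $F$ is holomorphic in $|x|<\rho$.

Choose $j$ with $|\alpha^{q^j}|<\rho$. Iteration gives $f(x)=v(x)F(x^{q^j})$ for a row $v$ of rational functions. Let $\nu\ge0$ bound the order of its pole at $\alpha$, and put $\theta=x\,d/dx$. Take the constant term of the Laurent expansion at $\alpha$. This writes $f(\alpha)$ as a known linear combination of the coordinates of $(F,\theta F,\ldots,\theta^\nu F)$ at $\alpha^{q^j}$. That vector solves a block triangular system with diagonal blocks $A,q^{-1}A,\ldots,q^{-\nu}A$, which is again defined and invertible in $0<|x|<\rho$.

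We are thus reduced to vectors $F_i(\alpha_i)$, where $F_i$ solves a system $[A_i]$ and $\alpha_i$ lies in such a punctured disc. Iterating the systems, we may also assume that any two $q_i$ are equal or multiplicatively independent.

\emph{One value of $q$.} Consider the indices with $q_i=q$. As in \cite{AF20}, we pass to several variables by a lemma of Loxton and van der Poorten \cite{LP}. It states that
$$\alpha_i=\zeta_i\beta^{\mu_i},\qquad\mu_i\in\mathbb N^m\setminus\{0\},$$
where the $\zeta_i$ are roots of unity and $\beta\in C^m$ has multiplicatively independent coordinates of modulus in $(0,1)$. These conditions are decidable, so such a presentation can be found by enumeration.

Replacing every $\alpha_i$ by $\alpha_i^{q^j}$, and $\beta$ by $\beta^{q^j}$, multiplies the vectors $F_i(\alpha_i)$ by known invertible matrices. So we may assume that the orders of the $\zeta_i$ are prime to $q$. After replacing $q$ by a power, we have $\zeta_i^q=\zeta_i$. Then
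$$\mathbf f(z)=\big(1,(F_i(\zeta_iz^{\mu_i}))_i\big)$$
solves the system with $T=q\,\Id$ and block diagonal matrix $1\oplus\bigoplus_iA_i(\zeta_iz^{\mu_i})$. The point $\beta$ is regular for this system.

Compute the ideal of relations $\pg$ of $\mathbf f$ by theorem~\ref{functions}. Then compute generators of $\pg\cap C[z,Y]$ and specialize them at $z=\beta$. The resulting polynomials vanish at $\mathbf f(\beta)$. They generate all its relations, by lemma~\ref{series}(2) and proposition~\ref{AF}(1), since the coordinate $1$ allows any relation to be made homogeneous.

\emph{Several values of $q$.} By proposition~\ref{AF}(2), the ideals obtained for the different values of $q$ together generate the full ideal.
\end{proof}

An \emph{automatic real number} is a sum $\sum_jc_jb^{-j}$ whose base-$b$ digits $c_j$ are produced by a finite automaton. A Mahler equation for $\sum_jc_jx^j$ can be computed from the automaton (see \cite{AF18}). Theorem~\ref{values} therefore gives the following.

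\begin{corollary}
Given finitely many automatic real numbers, in arbitrary integer bases, one can compute all their algebraic relations. In particular, one can decide whether they are algebraically independent.
\end{corollary}

\section{Examples}\label{s6}

\subsection{A Dihedral Group in One Variable}

Take $\sigma(z)=z^2$ and
$$A=\begin{pmatrix}0&1\\ \frac1{1+z}&0\end{pmatrix}.$$
The group $H$ of monomial matrices is defined by a $\sigma$-ideal, and $H^u$ is trivial. We can therefore enter the procedure with this group. Its components are rational, so no extension of scalars is needed. On the diagonal component we have $p=2$, $u_1=X_{11}$, $u_2=X_{22}$ and
$$a_1=\frac1{1+z},\qquad a_2=\frac1{1+z^2},\qquad a_1a_2=\frac{\tau(g)}g\quad\text{for }g=\frac1{1-z}.$$

Thus $(1,1)\in L$. If $L$ were larger than $\Z(1,1)$, there would be a nonzero rational function $h$ with $h(z^4)=(1+z)^eh(z)$ and $e\ne0$. It would have the same order at $\zeta$ and at $\zeta^4$ for every $\zeta\in C^\times\setminus\{-1\}$. Each of $1$ and $-1$ has an infinite chain of distinct iterated fourth roots different from $-1$. So $h$ would have order zero at both points, contradicting the equation at $z=-1$.

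Hence $G$ is the infinite dihedral group of monomial matrices whose two nonzero entries have product $1$. A reduction is
$$P=\begin{pmatrix}1&0\\0&\frac1{1-z}\end{pmatrix},\qquad P[A]=\begin{pmatrix}0&\frac1{1-z}\\1-z&0\end{pmatrix}\in G(k).$$
The series $f=\prod_{j\ge0}(1+z^{4^j})$ gives the solution $(f(z),f(z^2))$. Its ideal of relations is generated by $(1-z)Y_1Y_2-1$. The point $1/2$ is regular, so the relations between the automatic numbers $f(1/2)$ and $f(1/4)$ are generated by $Y_1Y_2-2$.

\subsection{A Tetrahedral Group in Two Variables}

Take the Fibonacci substitution $\sigma(x)=xy$, $\sigma(y)=x$. Its eigenvalues $(1\pm\sqrt5)/2$ lie on opposite sides of the unit circle. Let
$$A=\begin{pmatrix}0&0&1\\1&0&0\\0&x&0\end{pmatrix},\qquad P=\begin{pmatrix}\sqrt x&0&0\\0&\sqrt y&0\\0&0&\sqrt{xy}\end{pmatrix}.$$
Then $P[A]$ is a cyclic permutation matrix $\Pi$. Let $G$ be the group of order $12$ generated by $\Pi$ and the diagonal sign matrices of determinant one.

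Identify the set $PG$ with $G$. The group $\mathrm{Gal}(k_2/k)$ acts on it through left multiplication by the sign matrices. The map $X\mapsto A^{-1}\sigma(X)$ acts through left multiplication by $\Pi^{-1}$. Together these actions are transitive. So the ideal of $PG$ in $R$ is a maximal $\sigma$-ideal, and the Galois group is $G\simeq A_4$. No point of $PG$ is rational over $k$, and all of them become rational over $k_2$, as lemma~\ref{kummer} predicts for a suitable $k_\ell$.

\end{document}
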